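\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Sharp bounds for all consecutive eigenvalue ratios\\ of domains with symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Payne--P\'olya--Weinberger conjecture,
\[
\lambda_{k+1}/\lambda_k\le j_{d/2,1}^2/j_{d/2-1,1}^2\qquad\text{for every }k\ge1,
\]
for two classes of bounded domains $\Omega\subset\R^d$. Here $\{\lambda_k\}$ are the Dirichlet eigenvalues of $\Omega$, and the right side is $\lambda_2/\lambda_1$ for a ball. The first class consists of the convex domains invariant under a reflection group of rank at least $C_0d^{2/3}$, where $C_0$ is an absolute constant. In high dimensions it contains every unconditional convex body, although symmetry is required in only a vanishing fraction of the variables. The second class consists of the domains invariant under $z\mapsto e^{i\theta}z$ in $\C^p$ or $\C^p\times\R$, with no condition on convexity or dimension. For such domains in $\C^p$ we obtain the stronger sharp bound
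\[
\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le\left(\frac{j_{d/2,1}}{j_{d/2-1,1}}-1\right)\sqrt{\lambda_1}.
\]
\end{abstract}

\section{Introduction}\label{intro}

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$ with Dirichlet conditions on a bounded open set $\Omega\subset\R^d$, $d\ge2$, and let $\overline{\lambda_k}:=\frac1k\sum_{j\le k}\lambda_j$. The oldest of the universal bounds, which constrain this sequence whatever the shape of $\Omega$, is due to Payne, P\'olya, and Weinberger \cite{PPW} (see \cite{Th} for $d>2$). It gives
\begin{equation}\label{ppw}
\lambda_{k+1}/\lambda_k\le1+4/d .
\end{equation}
H.~C.~Yang \cite{Yang} strengthened this to
\begin{equation}\label{yang}
\lambda_{k+1}\le(1+4/d)\,\overline{\lambda_k}.
\end{equation}
Harrell and Stubbe \cite{HS} derived such inequalities from trace identities, and Harrell and Hermi \cite{HH} turned those identities into differential inequalities for Riesz means. Among their consequences is the Weyl-type bound
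\begin{equation}\label{hh}
\lambda_{k+1}\le(1+4/d)\,(k/j)^{2/d}\,\overline{\lambda_j},\qquad k\ge j,
\end{equation}
whose case $j=1$ is due to Cheng and Yang \cite{CY}.

The factor $1+4/d$ common to these bounds is not the best one in \eqref{ppw}. Write $j_\nu=j_{\nu,1}$ for the first positive zero of the Bessel function $J_\nu$. The conjecture originating in \cite{PPW} is that no ratio of consecutive eigenvalues of any domain exceeds the first such ratio of the ball:
\begin{equation}\label{conj}
\frac{\lambda_{k+1}}{\lambda_k}\le K_d:=\frac{j_{d/2}^2}{j_{d/2-1}^2}\qquad\text{for all }k\ge1 .
\end{equation}
Ashbaugh and Benguria \cite{AB1,AB2} proved that
\begin{equation}\label{ab}
\lambda_2/\lambda_1\le K_d,
\end{equation}
and among convex domains only balls give equality. They settled $k=2,3$ by applying \eqref{ab} to the nodal domains of a second eigenfunction \cite{AB3}. Recently Song and Zhang \cite{SZ} settled $k=4$, and Huang, Song, Zhou, and Zou \cite{HSZZ1} proved \eqref{conj} for all $k$ when $d=2$. (For the companion conjecture on $(\lambda_2+\dots+\lambda_{d+1})/\lambda_1$, now also a theorem, see \cite{HSZZ2} and the independent work of Chen and Yang cited there.) For $d\ge3$ and $k\ge5$ the conjecture is open, even for convex domains.

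High dimensions leave very little room, since $K_d$ differs from $1+4/d$ by only $O(d^{-5/3})$. The purpose of this article is to prove \eqref{conj}, with its exact constant and for every index, for large classes of domains in such dimensions. Section~\ref{convex} treats convex domains with about $d^{2/3}$ independent hyperplanes of symmetry. Section~\ref{circular} treats circular domains in every dimension. We do not prove \eqref{conj} for arbitrary domains.

Our main argument does not try to construct sharp trial functions orthogonal to $k$ unknown eigenfunctions. A gap violating \eqref{conj} would make the trace inequalities of \cite{HS,HH} almost exact. For a symmetric convex domain we show that this forces the gap to lie inside the \emph{first} gap of a subdomain, to which \eqref{ab} applies.

\section{Consecutive ratios for convex domains with reflection symmetry}\label{convex}

A \emph{root} of a finite reflection group $W$ is a unit normal to one of its reflecting hyperplanes. The \emph{rank} of $W$ is the dimension of the span of its roots. The main result is the following.

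\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. If a bounded convex domain $\Omega\subset\R^d$ is invariant under a finite reflection group of rank at least $C_0d^{2/3}$, then
\[
\lambda_{k+1}/\lambda_k\le K_d\qquad\text{for all }k\ge1 .
\]
Equality holds only if $k=1$ and $\Omega$ is a ball.
\end{theorem}

\begin{remarks}
1. The hypothesis implies $d\ge C_0^3$. For large $d$ it holds for all unconditional convex domains (those invariant under changes of sign of the coordinates) and for all convex domains invariant under permutations of the coordinates. It also holds if either symmetry involves only $C_0d^{2/3}+1$ of the coordinates.

2. Without convexity the statement would contain the whole conjecture for $d\ge C_0^3$. Indeed, any bounded open set can be placed in an orthant, and the union of its $2^d$ mirror images has the same spectral gaps.
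\end{remarks}

The proof rests on three lemmas. In them $D$ is a bounded open set with eigenvalues $\lambda_j$ and real orthonormal eigenfunctions $u_j$, scaled so that for a given index $m$,
\begin{equation}\label{gap}
\lambda_m=a,\qquad\lambda_{m+1}=a+1 .
\end{equation}
We let $P$ be the orthogonal projection onto $E:=\operatorname{span}\{u_1,\dots,u_m\}$ and extend functions by zero outside $D$. We write $Q_z(v):=\|\nabla v\|^2-z\|v\|^2$, summed over components if $v$ is vector valued. For real Lipschitz $w$,
\begin{equation}\label{ims}
Q_z(wu_j)=(\lambda_j-z)\|wu_j\|^2+\|u_j\nabla w\|^2 .
\end{equation}

The first lemma collects known consequences of the sum rules in \cite{HS,LP}.

\begin{lemma}\label{sumrule}
Assume \eqref{gap}. For every unit vector $e$,
\[
\|\partial_eu_m\|^2\ge\frac14,\qquad
T_e:=\frac1m\sum_{j\le m}\|\partial_eu_j\|^2\ge\frac14,\qquad
\sum_{j\le m}\|(1-P)(e\cdot x)u_j\|^2\le m .
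\]
\end{lemma}

\begin{proof}
Put $X_{jl}=\int(e\cdot x)u_ju_l$. Since $(-\Delta-\lambda_j)(e\cdot x)u_j=-2\partial_eu_j$,
\[
\sum_l(\lambda_l-\lambda_j)X_{jl}^2=1,\qquad\sum_l(\lambda_l-\lambda_j)^2X_{jl}^2=4\|\partial_eu_j\|^2 .
\]
The first claim follows because $s^2\ge s$ for every $s=\lambda_l-\lambda_m$. On summing the first rule over $j\le m$, the terms with $l\le m$ cancel, leaving $\sum_{j\le m<l}(\lambda_l-\lambda_j)X_{jl}^2=m$. Here $\lambda_l-\lambda_j\ge1$, which gives the other two claims.
\end{proof}

The bound on $T_e$ improves by a fixed amount when $D$ narrows away from a flat wall.

\begin{lemma}\label{wall}
There is an absolute constant $c_1>0$ such that the following holds. Suppose that $D\subset\{x_1>0\}$, and that $(s,x')\in D$ whenever $(x_1,x')\in D$ and $0<s<x_1$. If \eqref{gap} holds and $a-\overline{\lambda_m}\le\frac1{12}$, then $T_{e_1}\ge\frac14+c_1$.
\end{lemma}

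\begin{proof}
Let $\chi(x_1)$ be $0$ for $x_1\le1$, be $1$ for $x_1\ge2$, and be linear in between. Put $Sv(x):=(\chi v)(x+e_1)$. Then $S$ is a contraction on $L^2$, and it preserves $H_0^1(D)$ by the hypothesis on $D$. We bound from both sides the trace on $E$ of the quadratic form
\[
\mathcal B(v):=\|(1-P)Sv\|^2-\int_{x_1<2}v^2 .
\]

The numbers $p_l:=\sum_{j\le m}\langle Su_j,u_l\rangle^2$ lie in $[0,1]$, so
\[
\sum_{j\le m}Q_a(Su_j)=\sum_l(\lambda_l-a)p_l\ge m(\overline{\lambda_m}-a)+\sum_{j\le m}\|(1-P)Su_j\|^2 .
\]
By \eqref{ims}, $Q_a(Su_j)=Q_a(\chi u_j)\le\int_{x_1<2}u_j^2$. Hence
\begin{equation}\label{Bupper}
\frac1m\operatorname{tr}_E\mathcal B\le a-\overline{\lambda_m}\le\frac1{12}.
\end{equation}

For the lower bound, choose an orthonormal basis $\psi_1,\dots,\psi_m$ of $E$ that diagonalizes $Px_1P$, with eigenvalues $y_j$. (This is Kivelson's construction of Wannier functions \cite{Ki}.) Then $F_j:=(x_1-y_j)\psi_j=(1-P)x_1\psi_j$. Let $\sigma_j:=\|\partial_1\psi_j+\frac12F_j\|$. Integration by parts gives $\sigma_j^2=\|\partial_1\psi_j\|^2+\frac14\|F_j\|^2-\frac12$, so Lemma~\ref{sumrule} yields
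\begin{equation}\label{sigma}
\frac1m\sum_{j\le m}\sigma_j^2\le T_{e_1}-\frac14 .
\end{equation}

Fix $j$ and put $q=x_1-y_j$. The operator $\mathsf a=\partial_1+q/2$ satisfies $[\mathsf a,\mathsf a^*]=1$ and $\mathsf a+\mathsf a^*=q$, and it annihilates $h(q):=(2\pi)^{-1/4}e^{-q^2/4}$. Expansion in Hermite functions of $q$ therefore gives an orthogonal decomposition
\[
\psi_j=h(q)\varphi(x')+\psi^\perp,\qquad\|\psi^\perp\|\le\sigma_j,\qquad\|q\psi^\perp\|\le(1+\sqrt2)\,\sigma_j .
\]
Since $\psi_j$ vanishes for $x_1<0$, we have $(1-\sigma_j^2)\int_{-\infty}^{-y_j}h^2\le\sigma_j^2$. Thus as $\sigma_j\to0$, at rates depending on nothing else, $y_j\to\infty$ and
\[
\int_{x_1<2}\psi_j^2\to0,\qquad\|F_j\|\to1,\qquad
\langle S\psi_j,F_j\rangle\to\int_\R h(q+1)\,q\,h(q)\,dq=-\tfrac12e^{-1/8}.
\]
Now $F_j\perp E$ and $\frac14e^{-1/4}>\frac16$. So there is an absolute $\sigma_0>0$ such that $\mathcal B(\psi_j)\ge\frac16$ whenever $\sigma_j\le\sigma_0$. In all cases $\mathcal B(\psi_j)\ge-1$, and therefore
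\[
\mathcal B(\psi_j)\ge\frac16-\frac76\,\frac{\sigma_j^2}{\sigma_0^2}\qquad\text{for every }j .
\]
Averaging and comparing with \eqref{Bupper} and \eqref{sigma} proves the lemma with $c_1=\sigma_0^2/14$.
\end{proof}

The last lemma says that in a convex domain the eigenfunction at the bottom of any gap other than the first can be modified locally so as to lower its energy by a definite amount. The tools are the Bakry--\'Emery calculus \cite{BGL} and the theorem of Brascamp and Lieb \cite{BL} that the positive ground state of a convex domain is log-concave. The use of $f^2$ as a spectral test function is in the spirit of \cite{Le}, and the combination $f^2+|\nabla f|^2/\eps$ is familiar from gradient estimates \cite{LY}.

\begin{lemma}\label{lower}
Let $D$ be convex with smooth boundary, and assume \eqref{gap} with $m\ge2$. Take $u_1>0$, and put
\[
\eps:=\lambda_m-\lambda_1,\qquad f:=u_m/u_1,\qquad\rho:=\bigl(f^2+|\nabla f|^2/\eps\bigr)^{1/2}.
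\]
Then $Q_a(\rho u_1)\le-c_2/\eps$, where $c_2>0$ is an absolute constant.
\end{lemma}

\begin{proof}
In this proof integrals and norms refer to the measure $u_1^2\,dx$. The operator $A=u_1^{-1}(-\Delta-\lambda_1)u_1$ has quadratic form $\int|\nabla\zeta|^2$ and no spectrum in $(\eps,\eps+1)$. Its form domain contains the Lipschitz functions and is preserved on multiplication by them. The function $f$ is smooth on $\overline D$, with $Af=\eps f$ and $\int f^2=1$. Put $\Gamma=|\nabla f|^2$. Bochner's formula and the concavity of $\log u_1$ give
\begin{equation}\label{bochner}
-\tfrac12A\Gamma\ge|\nabla^2f|^2-\eps\Gamma .
\end{equation}
No boundary terms arise below, since the weight vanishes on $\partial D$.

\emph{Step 1: $\eps\ge1/11$.} Let $I=\int f^4$, and define $X\ge0$ by $\int\Gamma^2=X^2\eps^2I$. Testing $Af=\eps f$ with $f^3$ gives $\int f^2\Gamma=\eps I/3$. Multiplying \eqref{bochner} by $\Gamma$ and using $|\nabla\Gamma|^2\le4\Gamma|\nabla^2f|^2$ gives $\frac34\int|\nabla\Gamma|^2\le\eps\int\Gamma^2$. Testing $Af=\eps f$ with $f\Gamma$, we then find
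\[
X^2\eps^2I=\eps\int f^2\Gamma-\int f\,\nabla f\cdot\nabla\Gamma\le\left(\tfrac13+\tfrac23X\right)\eps^2I ,
\]
so $X\le1$. Since $(A-\eps)f^2=\eps f^2-2\Gamma$ and $A-\eps\le(A-\eps)^2$,
\[
\tfrac13\eps I=\langle f^2,(A-\eps)f^2\rangle\le\|(A-\eps)f^2\|^2=\left(4X^2-\tfrac13\right)\eps^2I\le\tfrac{11}3\eps^2I .
\]

\emph{Step 2: what the energy of $\rho$ controls.} By analyticity $\nabla f\ne0$ almost everywhere. Put $\gamma=|\nabla f|/\sqrt\eps$, write $(f,\gamma)=\rho(\cos\vartheta,\sin\vartheta)$, and let $J=\rho\nabla\vartheta$. Then
\begin{equation}\label{polar}
\nabla f=\cos\vartheta\,\nabla\rho-\sin\vartheta\,J,\qquad|\nabla f|^2+|\nabla\gamma|^2=|\nabla\rho|^2+|J|^2 .
\end{equation}
We have $\int\gamma^2=1$ and $\int\rho^2=2$, and integration of \eqref{bochner} gives $\int|\nabla\gamma|^2\le\eps$. Consequently
\begin{equation}\label{eta}
\eta^2:=-Q_a(\rho u_1)=2\eps-\int|\nabla\rho|^2\ge\int|J|^2 ,
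\end{equation}
and we take $\eta\ge0$. Let $p=\nabla\rho\cdot\nabla f/|\nabla f|$, and put
\[
Y_1=p-\sqrt\eps\,\rho\sin2\vartheta,\qquad Y_2=\sqrt\eps\,\rho\cos2\vartheta .
\]
By \eqref{polar}, $p\cos\vartheta\ge\sqrt\eps\,\gamma-|J|$, and by \eqref{eta}, $\int p^2\le2\eps$. Hence
\[
\int(Y_1^2+Y_2^2)=\int p^2-4\sqrt\eps\int\gamma\,p\cos\vartheta+2\eps\le4\sqrt\eps\,\eta .
\]
It follows that
\begin{equation}\label{xi}
Z:=\frac{\nabla\rho\cdot\nabla f}{\rho}-\eps f=\sqrt\eps\,(Y_1\sin\vartheta-Y_2\cos\vartheta)
\quad\text{satisfies}\quad\|Z\|^2\le4\eps^{3/2}\eta .
\end{equation}

\emph{Step 3: an approximate eigenfunction in the gap.} Let $\tau=(2\eps)^{-1/2}$ and $G=f\rho^{i\tau}$. This is a Lipschitz function of norm one, and by \eqref{polar},
\[
\nabla G=\rho^{i\tau}\bigl((1+i\tau)\nabla f+i\tau\sin\vartheta\,J\bigr).
\]
For $\zeta$ in the form domain, test $Af=\eps f$ with $(\rho+s)^{i\tau}\zeta$ and let $s\downarrow0$. Dominated convergence applies because $|\nabla f|\le\sqrt\eps\,\rho$, and we obtain
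\[
\int\rho^{i\tau}\,\nabla f\cdot\nabla\zeta=\int\rho^{i\tau}\bigl((1-i\tau)\eps f-i\tau Z\bigr)\zeta .
\]
Since $(1+\tau^2)\eps=\eps+\frac12$, the last two formulas give
\[
\int\Bigl(\nabla G\cdot\nabla\zeta-(\eps+\tfrac12)G\zeta\Bigr)
=i\tau\int\rho^{i\tau}\Bigl(\sin\vartheta\,J\cdot\nabla\zeta-(1+i\tau)Z\zeta\Bigr).
\]
Choose $\zeta=(A-\eps-\frac12)^{-1}\overline G$. The left side equals $1$, while $\|\zeta\|\le2$ and $\|\nabla\zeta\|^2\le4\eps+4$. By \eqref{eta}, \eqref{xi}, and Step~1,
\[
1\le\tau\eta\sqrt{4\eps+4}+4\tau\sqrt{1+\tau^2}\,\eps^{3/4}\eta^{1/2}\le17(\eps\eta^2)^{1/2}+8(\eps\eta^2)^{1/4}.
\]
Thus $\eps\eta^2$ is bounded below by a positive absolute constant.
\end{proof}

We also need two classical facts: $\nu\mapsto j_\nu$ is increasing and concave on $[0,\infty)$ \cite{El}, and $j_\nu=\nu+O(\nu^{1/3})$ as $\nu\to\infty$ \cite{Wa}. Together they imply $j_{\nu+1}-j_\nu\ge1$, and hence
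\begin{equation}\label{bessel}
\frac4{K_d-1}\le2j_{d/2-1}\le d+Cd^{1/3}.
\end{equation}
Here and below $C$ denotes absolute constants that do not depend on $C_0$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $W$ be the group, and put the origin at the centroid of $\Omega$. We take $C_0$ large, so that $d\ge C_0^3$ is large as well. Suppose that $\lambda_{k+1}(\Omega)\ge K_d\lambda_k(\Omega)$. We must show that $k=1$ and that $\Omega$ is a ball.

\emph{Step 1: cutting along mirrors.} Choose a family $e_1,\dots,e_\ell$ of mutually orthogonal roots, possibly empty, that is maximal subject to the condition that
\[
D:=\{x\in\Omega:\ e_i\cdot x>0\text{ for all }i\le\ell\}
\]
satisfy $\lambda_1(D)\le\lambda_k(\Omega)$. By odd reflection, every eigenvalue of $D$ is an eigenvalue of $\Omega$. So for some $m\ge1$,
\[
\lambda_m(D)\le\lambda_k(\Omega)<\lambda_{k+1}(\Omega)\le\lambda_{m+1}(D).
\]
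If $m=1$, then \eqref{ab} shows that the convex domain $D$ is a ball. This forces $\ell=0$, $D=\Omega$, and $k=1$, as required. We therefore assume $m\ge2$ and seek a contradiction.

From now on eigenvalues and eigenfunctions are those of $D$, scaled as in \eqref{gap}. Since $1+1/a\ge K_d$, \eqref{bessel} gives
\begin{equation}\label{kappa}
4a\le d+Cd^{1/3}.
\end{equation}

\emph{Step 2: there are few cuts.} By \eqref{yang} and \eqref{kappa}, $a-\overline{\lambda_m}\le4a/d-1\le\frac1{12}$. Because $\Omega$ is convex and symmetric about $e_i^\perp$, Lemma~\ref{wall} applies to $D$ in each direction $e_i$. Complete these directions to an orthonormal basis and use Lemma~\ref{sumrule} for the remaining ones. This gives $a\ge\overline{\lambda_m}\ge d/4+c_1\ell$, so $\ell\le Cd^{1/3}$.

Let $W'$ be the group generated by the reflections whose roots are orthogonal to $e_1,\dots,e_\ell$. Let $V$ be the span of these roots, and $n=\dim V$. Passing from a root system to the roots orthogonal to one given root lowers the rank by at most $8$. Indeed, only one irreducible component is affected, the loss is at most $2$ for the types $A$, $B$, and $D$, and all other irreducible types have rank at most $8$ \cite{Hu}. Therefore
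\begin{equation}\label{rank}
n\ge C_0d^{2/3}-8\ell\ge\tfrac12C_0d^{2/3}.
\end{equation}
The group $W'$ preserves $D$, and by the maximality in Step~1,
\begin{equation}\label{half}
\lambda_1(D\cap\{e\cdot x>0\})>\lambda_m(D)\qquad\text{for every root $e$ of }W'.
\end{equation}

In the rest of the proof we use only that $D$ is convex and $W'$-invariant, that $m\ge2$, and that \eqref{gap} and \eqref{kappa}--\eqref{half} hold. We may therefore suppose that $\partial D$ is smooth. To see this, replace $D$ by $\{\operatorname{dist}(\cdot,D)*\varphi_s<s\}$, where $\varphi_s$ is a radial mollifier supported in the ball of radius $s$. Dirichlet eigenvalues of convex domains are continuous under Hausdorff convergence. For small $s$ all the listed properties persist, after rescaling and enlarging $C$ in \eqref{kappa}.

\emph{Step 3: an inequality for invariant functions.} Each of $u_1,\dots,u_m$ is $W'$-invariant, since a nonzero odd part under a reflection would contradict \eqref{half}. Let $y$ be the orthogonal projection of $x$ onto $V$, and put $r=|y|$ and $\Phi=n/r^2$. Hardy's inequality in $V$ reads
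\begin{equation}\label{hardy}
\int\Phi\,U^2\le\frac{4n}{(n-2)^2}\,\|\nabla_yU\|^2,\qquad U\in H_0^1(D).
\end{equation}
Let $U\in H_0^1(D)$ be $W'$-invariant. For $j\le m$ the vector $\int(y/r)Uu_j\in V$ is fixed by $W'$, and so it is zero. Thus the components of $yU/r$, which lie in $H_0^1(D)$ by \eqref{hardy}, are orthogonal to $E$. Since $|\nabla(yU/r)|^2=|\nabla U|^2+(n-1)U^2/r^2$, the Rayleigh principle gives
\begin{equation}\label{invariant}
-Q_a(U)\le\int(\Phi-1)U^2 .
\end{equation}
Put $L=d/n\ge1$. With $U=u_1$, \eqref{invariant} and \eqref{hardy} show that
\begin{equation}\label{depth}
\eps=\lambda_m-\lambda_1\le CL .
\end{equation}

\emph{Step 4: $u_m$ is concentrated where $\Phi$ is near $1$.} Write $u=u_m$. Lemma~\ref{sumrule}, used in the $d-n$ directions of $V^\perp$, gives $4\|\nabla_yu\|^2\le4a-(d-n)\le n+Cd^{1/3}$. By \eqref{hardy},
\begin{equation}\label{mean}
\int(\Phi-1)u^2\le\xi:=Cd^{1/3}/n .
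\end{equation}
As in Step~3, the components of $yu$ are orthogonal to $E$, so $\|yu\|^2\le Q_a(yu)=n$ by \eqref{ims}. In other words $\int\Phi^{-1}u^2\le1$. Adding \eqref{mean}, we get
\begin{equation}\label{var}
\int\Phi^{-1}(\Phi-1)^2u^2\le\xi .
\end{equation}

Next let $M=\int\Phi(\Phi-1)^2u^2$. This is finite because $u$ is bounded and $n$ is large. For the same reason $\Phi$ may be used as a multiplier, by truncation. We have
\[
|\nabla\Phi|^2=4\Phi^3/n,\qquad\Phi^3\le4\Phi(\Phi-1)^2+8 .
\]
Apply \eqref{hardy} to $(\Phi-1)u$, and then use \eqref{ims}, the Cauchy--Schwarz inequality, and \eqref{var}:
\[
M\le\frac Cn\left(a\int(\Phi-1)^2u^2+\int|\nabla\Phi|^2u^2\right)\le CL\sqrt{M\xi}+\frac{C(M+2)}{n^2}.
\]
Hence $M\le C(1+L^2\xi)$. By \eqref{rank}, $L\xi\le C$, so $M\le CL$ and
\begin{equation}\label{grad}
\int|\nabla\Phi|^2u^2\le CL/n .
\end{equation}

\emph{Step 5: the contradiction.} Let $f$ and $\rho$ be as in Lemma~\ref{lower}. The function $U=\rho u_1$ is $W'$-invariant and belongs to $H_0^1(D)$. Testing the equation $Af=\eps f$ with $(\Phi-1)f$, we find
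\[
\eps\int(\Phi-1)U^2=2\eps\int(\Phi-1)u^2-\int f\,\nabla f\cdot\nabla\Phi\;u_1^2 .
\]
The left side is at least $c_2$, by Lemma~\ref{lower} and \eqref{invariant}. On the right we use $\int|\nabla f|^2u_1^2=\eps$ together with \eqref{depth}, \eqref{mean}, and \eqref{grad}. This gives
\[
c_2\le2\eps\xi+\left(\frac{C\eps L}n\right)^{1/2}\le C\left(\frac{d^{4/3}}{n^2}+\frac d{n^{3/2}}\right).
\]
By \eqref{rank} the last expression is at most $C(C_0^{-2}+C_0^{-3/2})$, which is less than $c_2$ when $C_0$ is large enough.
\end{proof}

\section{Difference inequalities and gap estimates for circular domains}\label{circular}

With a continuous symmetry, neither convexity nor high dimension is needed. Identify $\R^d$ with $\C^p$ if $d=2p$, and with $\C^p\times\R$ if $d=2p+1$. Write $x=(z,t)$, the variable $t$ being absent in even dimensions. We call $\Omega$ \emph{circular} if it is invariant under $(z,t)\mapsto(e^{i\theta}z,t)$ for all real $\theta$. The unit ball of any complex norm is an example.

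A function has \emph{charge} $\ell\in\mathbb Z$ if $u(e^{i\theta}z,t)=e^{i\ell\theta}u(z,t)$. On a circular set the Laplacian preserves charge, and functions of different charges are orthogonal. Let $\Lambda_\ell$ be the lowest eigenvalue of charge $\ell$. Then $\Lambda_{-\ell}=\Lambda_\ell\to\infty$ as $\ell\to\infty$. Averaging a nonnegative ground state over $\theta$ shows that $\Lambda_0=\lambda_1$.

\begin{theorem}\label{circ}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded circular open set. Given $k\ge1$, let $\ell\ge0$ be the largest integer with $\Lambda_\ell\le\lambda_k$. Then
\begin{equation}\label{circ1}
\lambda_{k+1}/\lambda_k\le K_{d+2\ell}\le K_d .
\end{equation}
If $d$ is even, then moreover
\begin{equation}\label{circ2}
\Lambda_{\ell+1}\le K_{d+2\ell}\,\Lambda_\ell\qquad\text{for every }\ell\ge0,
\end{equation}
and consequently $\Lambda_\ell/j_{d/2-1+\ell}^2$ is a nonincreasing function of $\ell\ge0$.
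\end{theorem}

\begin{remark}
The ball gives equality in \eqref{circ2} for every $\ell$. It also gives equality in the first inequality of \eqref{circ1} for $k=1$ and for $k=d+1$.
\end{remark}

Fix $\ell\ge0$, and set $N=d+2\ell$, $\nu=N/2-1$, $\alpha=j_\nu$, and $\beta=j_{\nu+1}$. Let
\[
g(r)=c\,\frac{J_{\nu+1}(\beta r)}{J_\nu(\alpha r)}\quad(0\le r<1),\qquad g(r)=1\quad(r\ge1),
\]
with $c$ chosen to make $g$ continuous. This is the multiplier of Ashbaugh and Benguria in dimension $N$. They showed \cite{AB1,AB2} that it is $C^1$ and nondecreasing, with $g(0)=0$ and $g'(1)=0$. Regarding $x=(z,t)$ as a vector with complex components, define the Lipschitz map $\mathbf G(x)=g(|x|)\,x/|x|$.

\begin{lemma}\label{raise}
If $u\in H^1(\R^d)$ has charge $\ell$, then $Q_{\beta^2}(\mathbf Gu)\le Q_{\alpha^2}(u)$.
\end{lemma}

\begin{proof}
By density we may take $u\in C_c^\infty(\R^d)$. Put $r=|x|$. For any $\psi$ of charge $\ell$,
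\[
\left|\nabla\left(\frac xr\,\psi\right)\right|^2=|\nabla\psi|^2+\frac{d-1}{r^2}|\psi|^2+\frac2{r^2}\operatorname{Im}(\overline\psi\,\partial_\theta\psi)=|\nabla\psi|^2+\frac{N-1}{r^2}|\psi|^2,
\]
where $\partial_\theta$ generates the circle action. No nonzero polynomial of degree less than $\ell$ has charge $\ell$. Hence $v(r):=r^{-\ell}u(r\,\cdot)$ is smooth on $[0,\infty)$ with values in $L^2(S^{d-1})$, and
\[
\mathcal E(r):=r^{d-3}\int_{S^{d-1}}\bigl(|\nabla_Su(r\,\cdot)|^2-\ell(\ell+d-2)|u(r\,\cdot)|^2\bigr)\ge0 .
\]
In polar coordinates,
\begin{align*}
Q_{\alpha^2}(u)&=\int_0^\infty\bigl(\|v'\|^2-\alpha^2\|v\|^2\bigr)r^{N-1}dr+\int_0^\infty\mathcal E\,dr,\\
Q_{\beta^2}(\mathbf Gu)&=\int_0^\infty\Bigl(\|(gv)'\|^2+\Bigl(\frac{N-1}{r^2}-\beta^2\Bigr)\|gv\|^2\Bigr)r^{N-1}dr+\int_0^\infty g^2\mathcal E\,dr .
\end{align*}
Since $g^2\le1$, it suffices to compare the first integrals. For this we use the radial case of the energy identity of Song and Zhang \cite[Proposition 3.2]{SZ} in dimension $N$, whose short derivation we include.

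Let $\phi=r^{-\nu}J_\nu(\alpha r)$, $w=1-g^2$, and $B=g'^2+\bigl((N-1)r^{-2}-\beta^2+\alpha^2\bigr)g^2$. The first integrand minus the second is
\begin{equation}\label{diff}
\Bigl(w\|v'\|^2+\tfrac12w'\,(\|v\|^2)'-(\alpha^2w+B)\|v\|^2\Bigr)r^{N-1}.
\end{equation}
On $(0,1)$ the Bessel equations for $\phi$ and $g\phi$ give $(r^{N-1}\phi^2w')'=-2r^{N-1}\phi^2B$. So there \eqref{diff} equals
\[
w\Bigl\|v'-\frac{\phi'}\phi v\Bigr\|^2r^{N-1}+\Bigl[\Bigl(w\frac{\phi'}\phi+\frac{w'}2\Bigr)\|v\|^2r^{N-1}\Bigr]' .
\]
The bracket vanishes at $r=0$, and also at $r=1$ because $w=O((1-r)^2)$. On $(1,\infty)$, \eqref{diff} equals $\bigl(\beta^2-\alpha^2-(N-1)r^{-2}\bigr)\|v\|^2r^{N-1}$. This is nonnegative, since using $g\phi$ as a radial trial function on the unit ball of $\R^N$ shows that $\alpha^2\le\beta^2-(N-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{circ}]
The inequality $K_{d+2\ell}\le K_d$ holds because $j_\nu$ is positive, increasing, and concave. There are two cases.

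\emph{Case I: $d$ is even.} Let $u$ be an eigenfunction of charge $\ell$ with eigenvalue $\Lambda_\ell$, and scale so that $\Lambda_\ell=\alpha^2$. Every component of $\mathbf Gu$ lies in $H_0^1(\Omega)$ and has charge $\ell+1$. Lemma~\ref{raise} thus gives $\Lambda_{\ell+1}\le\beta^2$, which is \eqref{circ2}. For the value of $\ell$ in \eqref{circ1} we have $\Lambda_\ell\le\lambda_k\le\lambda_{k+1}\le\Lambda_{\ell+1}$, and \eqref{circ1} follows.

\emph{Case II: $d$ is odd.} We may assume that $\lambda_{k+1}>\lambda_k=\alpha^2$. Let $E$ be the complex span of the first $k$ eigenfunctions, and let $E_\ell\ne\{0\}$ be its subspace of charge $\ell$. Center $\mathbf G$ at the point $(0,t_0)$, and call its last component $G_{t_0}$. The Hermitian form $\int G_{t_0}|u|^2$ on $E_\ell$ is positive definite for $t_0\ll0$ and negative definite for $t_0\gg0$. For some $t_0$ its kernel therefore contains a nonzero $u$. (This is a one-variable analogue of the choice of center in \cite{HSZZ1}.)

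The function $G_{t_0}u$ has charge $\ell$ and is orthogonal to $E_\ell$, so it is orthogonal to $E$. The other components of $\mathbf Gu$ have charge $\ell+1$, which does not occur in $E$. By the Rayleigh principle and Lemma~\ref{raise},
\[
(\lambda_{k+1}-\beta^2)\|\mathbf Gu\|^2\le Q_{\beta^2}(\mathbf Gu)\le Q_{\alpha^2}(u)\le0 .\qedhere
\]
\end{proof}

The monotonicity in Theorem~\ref{circ} lets us measure every gap against the fundamental frequency.

\begin{corollary}\label{freq}
For a bounded circular open set in even dimension $d$, and all $k\ge1$,
\begin{equation}\label{freq1}
\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le\bigl(\sqrt{K_d}-1\bigr)\sqrt{\lambda_1},
\end{equation}
with equality for the ball when $k=1$. Consequently
\begin{equation}\label{freq2}
\lambda_{k+1}-\lambda_k\le(K_d-1)\sqrt{\lambda_1\lambda_k}\le(K_d-1)\sqrt{1+4/d}\;\lambda_1\,k^{1/d}.
\end{equation}
\end{corollary}

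\begin{proof}
Take $\ell$ as in \eqref{circ1}, and let $\nu=d/2-1+\ell$. By \eqref{circ2},
\[
\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le\sqrt{\Lambda_{\ell+1}}-\sqrt{\Lambda_\ell}\le(j_{\nu+1}-j_\nu)\cdot\frac{\sqrt{\Lambda_\ell}}{j_\nu}.
\]
Both factors on the right are nonincreasing in $\ell$, and setting $\ell=0$ gives \eqref{freq1}. Multiplying by $\sqrt{\lambda_{k+1}}+\sqrt{\lambda_k}\le(\sqrt{K_d}+1)\sqrt{\lambda_k}$ and using \eqref{hh} with $j=1$ gives \eqref{freq2}.
\end{proof}

\section{Comparison with earlier bounds}\label{comparison}

The results of \cite{AB1,AB3,SZ,HSZZ1} hold for arbitrary domains but require $k\le4$ or $d=2$. Theorems~\ref{main} and \ref{circ} assume symmetry, and in exchange give the sharp constant for all $k$ in arbitrarily high dimensions. Both classes contain the ball, so $K_d$ cannot be lowered in either.

For general domains, the gap estimate of Chen, Zheng, and Yang \cite{CZY}, taken with the constant of \eqref{hh}, is the outer inequality of \eqref{freq2} with $4/\sqrt d$ in place of $K_d-1$. Since $K_d-1<4/d$, Corollary~\ref{freq} gains more than a factor $\sqrt d$ on circular domains. Table~\ref{tab} lists the constants.

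\begin{table}[ht]
\centering
\caption{Constants for consecutive ratios and for gaps.}\label{tab}
\medskip
\begin{tabular}{|c|c|c|c|c|}
\hline
$d$ & $1+4/d$ in \eqref{ppw} & $K_d$ in \eqref{circ1} & $4/\sqrt d$ in \cite{CZY} & $K_d-1$ in \eqref{freq2}\\
\hline
2 & 3.000 & 2.539 & 2.828 & 1.539\\
4 & 2.000 & 1.796 & 2.000 & 0.796\\
6 & 1.667 & 1.543 & 1.633 & 0.543\\
10 & 1.400 & 1.336 & 1.265 & 0.336\\
20 & 1.200 & 1.175 & 0.894 & 0.175\\
\hline
\end{tabular}
\end{table}

The constant $C_0$ of Theorem~\ref{main} can be extracted from the proof, but the resulting value is large and we have not computed it. That theorem thus says nothing about low dimensions. For $d\ge3$ and $k\ge5$, \eqref{conj} remains open for domains without symmetry, including convex ones.

\begin{thebibliography}{99}

\bibitem{AB1} M.~S. Ashbaugh and R.~D. Benguria, A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions, \emph{Ann. of Math.} 135 (1992), 601--628.

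\bibitem{AB2} M.~S. Ashbaugh and R.~D. Benguria, A second proof of the Payne--P\'olya--Weinberger conjecture, \emph{Comm. Math. Phys.} 147 (1992), 181--190.

\bibitem{AB3} M.~S. Ashbaugh and R.~D. Benguria, Isoperimetric bounds for higher eigenvalue ratios for the $n$-dimensional fixed membrane problem, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 123 (1993), 977--985.

\bibitem{BGL} D. Bakry, I. Gentil, and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{CZY} D. Chen, T. Zheng, and H. Yang, Estimates of the gaps between consecutive eigenvalues of Laplacian, \emph{Pacific J. Math.} 282 (2016), 293--311.

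\bibitem{CY} Q.-M. Cheng and H.~C. Yang, Bounds on eigenvalues of Dirichlet Laplacian, \emph{Math. Ann.} 337 (2007), 159--175.

\bibitem{El} \'A. Elbert, Concavity of the zeros of Bessel functions, \emph{Studia Sci. Math. Hungar.} 12 (1977), 81--88.

\bibitem{HH} E.~M. Harrell II and L. Hermi, Differential inequalities for Riesz means and Weyl-type bounds for eigenvalues, \emph{J. Funct. Anal.} 254 (2008), 3173--3191.

\bibitem{HS} E.~M. Harrell II and J. Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, \emph{Trans. Amer. Math. Soc.} 349 (1997), 1797--1809.

\bibitem{HSZZ1} L.-H. Huang, Z. Song, Y. Zhou, and W. Zou, On the planar Payne--P\'olya--Weinberger conjecture for ratios of consecutive Dirichlet eigenvalues, arXiv:2611.40467.

\bibitem{HSZZ2} L.-H. Huang, Z. Song, Y. Zhou, and W. Zou, On the Payne--P\'olya--Weinberger conjecture for the sum of Dirichlet eigenvalue ratios, arXiv:2612.39193.

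\bibitem{Hu} J.~E. Humphreys, \emph{Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.

\bibitem{Ki} S. Kivelson, Wannier functions in one-dimensional disordered systems: application to fractionally charged solitons, \emph{Phys. Rev. B} 26 (1982), 4269--4277.

\bibitem{Le} M. Ledoux, Chaos of a Markov operator and the fourth moment condition, \emph{Ann. Probab.} 40 (2012), 2439--2459.

\bibitem{LP} M. Levitin and L. Parnovski, Commutators, spectral trace identities, and universal estimates for eigenvalues, \emph{J. Funct. Anal.} 192 (2002), 425--445.

\bibitem{LY} P. Li and S.-T. Yau, Estimates of eigenvalues of a compact Riemannian manifold, \emph{Proc. Sympos. Pure Math.} 36 (1980), 205--239.

\bibitem{PPW} L.~E. Payne, G. P\'olya, and H.~F. Weinberger, On the ratio of consecutive eigenvalues, \emph{J. Math. and Phys.} 35 (1956), 289--298.

\bibitem{SZ} Z. Song and R. Zhang, A sharp isoperimetric bound for the ratio of the fifth and fourth eigenvalues of Dirichlet Laplacian, arXiv:2610.31088.

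\bibitem{Th} C.~J. Thompson, On the ratio of consecutive eigenvalues in $N$-dimensions, \emph{Stud. Appl. Math.} 48 (1969), 281--283.

\bibitem{Wa} G.~N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Yang} H.~C. Yang, An estimate of the difference between consecutive eigenvalues, preprint IC/91/60, ICTP, Trieste, 1991.

\end{thebibliography}
\end{document}
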